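\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{IntroThm}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{IntroRem}{Remark}
\numberwithin{equation}{section}

\newcommand{\mS}{\mathbb S}
\newcommand{\F}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\sA}{\mathcal A}
\newcommand{\sP}{\mathcal P}
\newcommand{\sV}{\mathcal V}
\newcommand{\Syn}{\mathrm{Syn}}
\newcommand{\Stable}{\mathrm{Stable}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\MUP}{\mathrm{MUP}}

\title{The d\'ecalage tower and nilpotence in characteristic $p^k$}
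\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the Adams filtration in connective modules over $E_\infty$-rings in which $p^k=0$. The largest filtration occurring in the first $n$ stems is $n^{1/2+o(1)}$ for $k=2$. For every $k\ge2$ it lies between constant multiples of $n^{1-1/k}$ and $n^{1-1/(k+1)}$. The upper bound comes from applying the Tate-valued Frobenius to the d\'ecalage of the Adams tower. Its proof does not use the nilpotence theorem of Devinatz--Hopkins--Smith, which is recovered as a consequence.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Levine \cite{Lev} showed that Voevodsky's slice tower for the motivic sphere realizes to the d\'ecalage of the Adams--Novikov tower. This is the tower obtained by taking connective covers termwise in the cosimplicial spectrum $\MU^{\otimes *+1}$ and then totalizing. The d\'ecalage is a filtered $E_\infty$-ring, and its modules have since been developed into the theory of synthetic spectra \cite{Pst}.

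A basic question about such a tower is the length of the filtration that it induces on the $n$th stem. For the Adams--Novikov tower of the sphere, the nilpotence theorem \cite{DHS} says that the length is $o(n)$. Hopkins and Smith conjectured that it is $n^{1/2+o(1)}$; see \cite{Hop} and \cite[conjecture 2.2]{Bur}.

For an $E_\infty$-ring in which $p^k=0$, the role of $\MU$ passes to $H\F_p$. If $k=1$, every module is a sum of Eilenberg--MacLane spectra, by the theorems of Steinberger and Hopkins--Mahowald \cite{BMMS, MNN}, so no non-zero class has positive Adams filtration. If $k\ge2$, mod $p$ homology still detects nilpotence. This is May's conjecture, proved by Hopkins and by Mathew--Naumann--Noel \cite{MNN}. The proof in \cite{MNN} gives explicit bounds $K(h)$-locally and then appeals to the nilpotence theorem, which yields no rate of growth.

We show that the multiplicative structure of the d\'ecalage gives a direct and quantitative answer. Fix a prime $p$. Let $g_k(n)$ be the supremum of the mod $p$ Adams filtrations of the non-zero classes in $\pi_iM$, where $i\le n$ and $M$ runs over the connective modules over all $E_\infty$-rings $R$ with $p^k=0$ in $\pi_0R$. For $k\ge2$ put
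\[
\theta=2+\log_p(1+p+\dots+p^{k-2}).
\]
Then $k\le\theta<k+1$, with $\theta=2$ for $k=2$.

\begin{IntroThm}\label{thm:Main}
Let $k\ge2$. There are constants $c_1,c_2>0$, depending only on $p$ and $k$, such that
\[
c_1\,n^{1-1/k}\ \le\ g_k(n)\ \le\ c_2\,(n\log n)^{1-1/\theta}
\]
for all $n\ge2$. In particular,
\[
g_2(n)=n^{1/2+o(1)},\qquad g_k(n)=O\bigl(n^{1-1/(k+1)}\bigr).
\]
\end{IntroThm}

Thus the square root law of Hopkins and Smith holds in characteristic $p^2$. Each further power of $p$ gives strictly faster growth, but there is always a power saving. We also obtain a polynomial form of May's conjecture.

\begin{IntroThm}\label{thm:May}
Let $k\ge2$. There is a constant $c$, depending only on $p$ and $k$, with the following property. Let $R$ be a connective $E_\infty$-ring and let $x\in\pi_nR$, $n\ge1$, satisfy $p^kx=0$ and map to zero in $H_n(R;\F_p)$. Then $x^N=0$ for $N\ge c\,n^{k+1}$. The exponent $k+1$ cannot be replaced by any number less than $k-1$.
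\end{IntroThm}

\begin{IntroRem}
The upper bounds use neither complex cobordism nor the nilpotence theorem. May's conjecture for $E_\infty$-rings and the nilpotence theorem follow from them; see corollary~\ref{cor:Nil} and remark~\ref{rem:DHS}.
\end{IntroRem}

\begin{IntroRem}
For $k\ge3$ we do not determine the exact exponent, although $\theta\to k$ as $p\to\infty$. Nor do we prove the Hopkins--Smith conjecture for the sphere itself.
\end{IntroRem}

The mechanism is the following. In a filtered $E_\infty$-ring, passing to the $C_p$-Tate construction multiplies by $p$ the filtration of every map defined over the sphere. After localizing above a line in the Adams chart, the fiber of $\mS\to H\F_p$ divides a fixed power of the filtration parameter $\tau$. After logarithmically many Tate constructions it is also divisible by a larger power of $\tau$, and Nakayama's lemma kills the fixed power. The relation $p^k=0$ lets us descend through each Tate construction, at the cost of a constant factor in the exponent.

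Several ingredients are adapted from earlier work. The effect of the Frobenius on filtrations is the idea behind Jones' theorem on root invariants \cite{Jon}; see \cite[appendix A]{AMMN} for the filtered Tate diagonal. The descent step is a variant of the power operation arguments of Nishida \cite{Nis} and of \cite{MNN}. Our localizations are modeled on Palmieri's \cite{Pal}. The vanishing of Tate spectra in their layers, and its use to split a transfer, are analogs of results of Kuhn \cite{Kuhn} and Clausen--Mathew \cite{CM}.

We begin with the main argument. In section~\ref{sec:Main} we fix notation, state three propositions and deduce the upper bounds. The propositions are proved in sections~\ref{sec:Frob}, \ref{sec:Loc} and \ref{sec:Tate}. Section~\ref{sec:Ex} constructs the examples that give the lower bounds.

\section{The vanishing curve}\label{sec:Main}

We work with $\infty$-categories and write $\otimes$ for the smash product. Put $H=H\F_p$, let $H_*$ denote mod $p$ homology, and let $\sA_*$ be the dual Steenrod algebra. Let
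\[
f:J\to\mS
\]
be the fiber of the unit $\mS\to H$. A class in $\pi_nX$ has \emph{Adams filtration at least $s$} if it lifts to $J^{\otimes s}\otimes X$. Suppose that $M$ is connective and $p^k\pi_*M=0$. Then each Postnikov truncation of $M$ is a finite extension of $H$-modules. So the Adams spectral sequence of $M$ converges strongly, and each non-zero class has finite filtration.

\subsection{Synthetic spectra}
Let $\Syn$ be the category of $H$-synthetic spectra. It is stable and presentably symmetric monoidal, with unit $\one$. We use the following facts from \cite[\S4]{Pst}, \cite[\S9]{BHS1} and \cite[appendix C]{BHS2}.

\begin{enumerate}
\item[(a)] There is an additive symmetric monoidal functor $\nu$ from spectra to $\Syn$. It preserves filtered colimits, and those cofiber sequences that are short exact on $H_*$. The spheres $S^{n,w}=\Sigma^{n-w}\nu S^w$ are compact invertible generators. We call $n$ the \emph{stem} and $s=w-n$ the \emph{filtration}. The map $\Sigma\nu X\to\nu\Sigma X$ is multiplication by an element $\tau\in\pi_{0,-1}\one$. Inverting $\tau$ is a symmetric monoidal localization from $\Syn$ to spectra, taking $\nu X$ to $X$.

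\item[(b)] The object $\one/\tau$ is a commutative algebra. Its modules form the symmetric monoidal category $\Stable(\sA_*)$ of complexes of injective comodules \cite[\S9.5]{HPS}, and $\nu X/\tau$ corresponds to $H_*X$. Thus $\pi_{n,n+s}(\nu X/\tau)=\Ext^{s,n+s}_{\sA_*}(\F_p,H_*X)$.

\item[(c)] For $M$ as above, a class in $\pi_nM$ has Adams filtration at least $s$ if and only if it comes from $\pi_{n,n+s}\nu M$.

\item[(d)] The mapping spectra $W(Y)^w=\operatorname{map}(S^{0,w},Y)$, with transition maps $\tau:W(Y)^{w+1}\to W(Y)^w$, define a lax symmetric monoidal functor $W$ from $\Syn$ to filtered spectra.
\end{enumerate}

Up to completion, $W(\nu X)$ is the d\'ecalage of $H^{\otimes *+1}\otimes X$ in the sense of \cite{Lev}. We regard comodules as objects of $\Syn$ by (b). For $Y\in\Syn$, the notation $H\otimes Y$ refers to the tensoring of $\Syn$ over spectra, so that $W(H\otimes Y)^w=H\otimes W(Y)^w$. This object should not be confused with $\nu H\otimes Y$.

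If $A$ is a commutative algebra and $I=\fib(\one\to A)$, then there is a cofiber sequence
\begin{equation}\label{eqn:Tot}
I^{\otimes r}\to\one\to\Tot_{r-1}(A^{\otimes *+1}),
\end{equation}
natural in $A$ and $r$ \cite[proposition 2.14]{MNN2}. Taking $A=\one/\tau$ shows that each $\one/\tau^a$ is a commutative algebra.

\begin{lem}\label{lem:Weight0}
For $w\le0$, inverting $\tau$ gives an equivalence $W(\one)^w\simeq\mS$. The map from $W(\one)^0$ to $W(\one)^0/W(\one)^1$ is the unit $\mS\to H$.
\end{lem}

\begin{proof}
The spectrum $W(\one)^w/W(\one)^{w+1}$ has homotopy groups $\Ext^{*,w}_{\sA_*}(\F_p,\F_p)$. These vanish for $w<0$ and reduce to $\F_p$ for $w=0$. The colimit of $W(\one)^w$ as $w\to-\infty$ is $\mS$.
\end{proof}

\subsection{Three propositions}
A \emph{filtered $E_\infty$-ring} is a commutative algebra $A=(\dots\to A^{1}\to A^0\to A^{-1}\to\dots)$ for the Day convolution. We write $\tau^a\in\pi_0A^{-a}$ for the image of $1\in\pi_0A^0$.

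\begin{prop}\label{prop:Frob}
Let $A$ be a filtered $E_\infty$-ring and let $\ell,D\ge1$ be integers. Suppose that
\begin{enumerate}
\item $\tau$ is nilpotent in $A$, and $p^\ell\tau=0$;
\item the composite $J\to\mS\to A^0$ lifts to $A^1$;
\item $\tau^D$ maps to zero in $\pi_0(H\otimes A^{-D})$.
\end{enumerate}
Put $\lambda=1+p+\dots+p^{\ell-1}$ and choose $j$ with $p^j>D$. Then $\tau^N=0$ in $A$ for $N=\lambda^j(D+jp^\ell)$.
\end{prop}

The point is that $N$ does not depend on the order of nilpotence assumed in (1).

For $m\ge0$ put
\[
q_m=2(p-1)p^m,\qquad d_m=q_m-\tfrac32,\qquad T_m=2(m+1)p^{m+1}.
\]
For a real number $c$, let $\sV_m(c)$ be the class of $Y\in\Syn$ such that
\[
\pi_{n,n+s}Y=0\quad\text{whenever}\quad d_ms-n>c.
\]

\begin{prop}\label{prop:Loc}
For each $m\ge0$ there is a commutative algebra $L_m$ in $\Syn$ such that, with $\Gamma_m=\fib(\one\to L_m)$, the following hold for all $a\ge1$.
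\begin{enumerate}
\item If $X$ is an $e$-connective spectrum, then $\Gamma_m\otimes\nu X/\tau^a$ lies in $\sV_m(T_m-e)$.
\item $\Gamma_m\otimes L_m/\tau^a=0$.
\item $\tau^{T_m}$ maps to zero in $\pi_{0,-T_m}(H\otimes L_m/\tau^a)$.
\end{enumerate}
\end{prop}

Set $L_{-1}=0$ and $\Gamma_{-1}=\one$. Let $R$ be a connective $E_\infty$-ring with $p^k=0$, fix $a\ge1$, and put
\[
A_m=L_m\otimes\nu R/\tau^a,\qquad A'_m=\sHom(\Gamma_{m-1},A_m).
\]
By (2), $L_{m-1}/\tau^a$ is an idempotent algebra over $\one/\tau^a$. Hence $\sHom(\Gamma_{m-1},-)$ is the Bousfield localization of $\one/\tau^a$-modules with respect to $\Gamma_{m-1}$. In particular $A'_m$ is a commutative $A_m$-algebra, and
\begin{equation}\label{eqn:Layer}
\Gamma_{m-1}\otimes A_m\simeq\Gamma_{m-1}\otimes A'_m.
\end{equation}

\begin{prop}\label{prop:Tate}
For all $m\ge0$ we have $p^{k-1}\tau=0$ in $\pi_{0,-1}A'_m$.
\end{prop}

\subsection{Proofs of the upper bounds}
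All implied constants depend only on $p$ and $k$.

\begin{proof}[Proof of the upper bound in theorem~\ref{thm:Main}]
Replacing $R$ by its connective cover, we may use the notation above. We apply proposition~\ref{prop:Frob} to $W(A'_m)$, with $\ell=k-1$, $D=T_m$ and $j=\lfloor\log_pT_m\rfloor+1$. Hypothesis (1) holds by proposition~\ref{prop:Tate} and because $\tau^a=0$. Hypothesis (2) holds by lemma~\ref{lem:Weight0}, and (3) by proposition~\ref{prop:Loc}(3). Since $\lambda=p^{\theta-2}$, we find that $\tau^{N'_m}=0$ in $A'_m$ for an integer $N'_m=O(T_m^{\theta-1})$ independent of $a$ and $R$.

Put $N_m=N'_0+\dots+N'_m$ and $N_{-1}=0$. The $T_m$ grow geometrically, so $N_m=O(T_m^{\theta-1})$. We claim that $\tau^{N_m}=0$ in $A_m$. Consider the cofiber sequence
\[
\Gamma_{m-1}\otimes A_m\to A_m\to L_{m-1}\otimes A_m.
\]
The last term is an $A_{m-1}$-algebra, so by induction $\tau^{N_{m-1}}$ lifts to the first term. That term is an $A'_m$-module by \eqref{eqn:Layer}, so its homotopy is killed by $\tau^{N'_m}$. This proves the claim.

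Now let $M$ be a connective $R$-module. Let $x\in\pi_iM$, $i\le n$, have Adams filtration at least $s$, and choose a lift $\tilde x\in\pi_{i,i+s}\nu M$. Suppose that
\[
d_m(s-N_m)-n>T_m.
\]
The class $\tau^{N_m}\tilde x$ maps to zero in the $A_m$-module $L_m\otimes\nu M/\tau^a$. By proposition~\ref{prop:Loc}(1), it is already zero in $\nu M/\tau^a$. This holds for every $a$, so $x$ has infinite Adams filtration by (c), and $x=0$. Therefore
\[
g_k(n)\le N_m+\frac{n+T_m}{d_m}\qquad\text{for all }m\ge0.
\]

Take $m$ minimal with $T_m\ge(n\log n)^{1/\theta}$. Then $T_m=O((n\log n)^{1/\theta})$ and $T_m/d_m=O(m+1)=O(\log n)$. Both terms on the right are then $O((n\log n)^{1-1/\theta})$.
\end{proof}

\begin{rem}
One can omit proposition~\ref{prop:Tate} and apply proposition~\ref{prop:Frob} directly to $W(A_m)$, with $\ell=k$. This gives $g_k(n)=O(n^{1-1/(k+2)})$. In particular, section~\ref{sec:Tate} is not needed for corollary~\ref{cor:Nil} below.
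\end{rem}

\begin{cor}\label{cor:Smash}
Let $k\ge2$ and $n\ge1$. Let $Y$ be a finite spectrum with cells in dimensions $0,\dots,n$, and let $g:Y\to\mS$ be zero on $H_*$. There is an $e=O(n^k)$ such that $g^{\otimes e}:Y^{\otimes e}\to\mS\to R$ is null for every $E_\infty$-ring $R$ with $p^k=0$.
\end{cor}

\begin{proof}
We may assume that $R$ is connective. The map $g$ factors through $J$. So $g^{\otimes e}$ defines a class of Adams filtration at least $e$ in $\pi_{ne}$ of the connective $R$-module $\Sigma^{ne}DY^{\otimes e}\otimes R$. It vanishes if $e>g_k(ne)$. As $g_k(ne)=O((ne)^{k/(k+1)})$, this holds when $e$ is a large enough multiple of $n^k$.
\end{proof}

\begin{proof}[Proof of the upper bound in theorem~\ref{thm:May}]
Replacing $x$ by $x^2$, we may assume that $n$ is even. Let $g:Y\to\mS$ be the restriction of $f$ to a finite $n$-skeleton of $J$. Since $R$ is connective, $x$ is the image under $g$ of a class in $\pi_n(Y\otimes R)$.

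Let $Z=\Sigma^n\mS/p^k$, and let $\Sym Z=\bigoplus_rD_rZ$ be the free $E_\infty$-ring on $Z$. Write $z\in\pi_n\Sym Z$ for the class of the bottom cell. There is an $E_\infty$-map $\Sym Z\to R$ taking $z$ to $x$. We have $p^k=0$ in $(\Sym Z)[z^{-1}]$, and the unit of this ring lies in the summand
\[
B=\colim_r\Sigma^{-nr}D_rZ.
\]
By corollary~\ref{cor:Smash}, $Y^{\otimes e}\to\mS\to B$ is null for some $e=O(n^k)$.

By \cite[theorem IX.2.1]{BMMS}, $H_*\Sym Z$ is the free graded commutative algebra on the admissible Dyer--Lashof monomials, subject to the usual excess condition, in the two generators of $H_*Z$. The class $z$ is a polynomial generator. Every other generator of weight $w$ has degree at least $nw+w/2$. Indeed, this holds for the top cell of $Z$ and for the monomials of length one in $z$, and each further operation multiplies the weight by $p$ and the degree by at least $p$.

For $r\ge1$ the spectrum $D_rZ$ is $p$-local of finite type. It follows that the cofiber of $\Sigma^{-nr}D_rZ\to B$ has no homotopy in degrees $\le r/2$. Taking $r=2ne+2$, we conclude that $Y^{\otimes e}\to\mS\to\Sigma^{-nr}D_rZ$ is null. Hence $x^r\circ g^{\otimes e}=0$. Since $x^e$ is the image under $g^{\otimes e}$ of a class in $\pi_*(Y^{\otimes e}\otimes R)$, we get $x^{r+e}=0$, with $r+e=O(n^{k+1})$.
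\end{proof}

The next statements are known \cite{MNN, HS}. We record them because the proof is independent of \cite{DHS}.

\begin{cor}\label{cor:Nil}
\begin{enumerate}
\item An $E_\infty$-ring $R$ with $H\ZZ\otimes R=0$ is zero.
\item A finite $p$-local spectrum $X$ with non-zero Euler characteristic generates the thick subcategory of all finite $p$-local spectra.
\end{enumerate}
\end{cor}

\begin{proof}
(1) The ring $R$ is rationally trivial, so it is a finite product of rings of prime power characteristic. We may thus assume $p^k=0$. Since $H\otimes R=0$, the unit is the image of a class in $\pi_0(Y\otimes R)$ for some finite skeleton $Y$ of $J$. Corollary~\ref{cor:Smash} gives $1=1^e=0$.

(2) Let $R$ be the finite localization of $\mS_{(p)}$ away from $X$ \cite{Mil}. It is an $E_\infty$-ring with $R\otimes X=0$. The spectrum $X$ has non-zero homology with both rational and mod $p$ coefficients, so $H\ZZ\otimes R=0$. By (1), $R=0$. Thus the compact object $\mS_{(p)}$ lies in the localizing subcategory generated by $X$, and hence in the thick subcategory.
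\end{proof}

\begin{rem}\label{rem:DHS}
Applying (1) to $R[x^{-1}]$ gives May's conjecture. The nilpotence theorem for connective ring spectra follows from (2) by a known argument, based on a construction of J.~Smith; see \cite{PS, Mat}. For every $\varepsilon>0$, that construction gives a non-zero finite $p$-local $X$ with even cells and the following property. For all connective $A$, the Adams--Novikov $E_2$-page of $X\otimes A$ vanishes above a line of slope $\varepsilon$.

Let $A$ be a connective $p$-local ring spectrum and let $x\in\pi_nA$ map to zero in $\MU_nA$. Then $x^i$ has Adams--Novikov filtration at least $i$. If $\varepsilon n<1$, it follows that $X\otimes A[x^{-1}]=0$. By (2), $A[x^{-1}]=0$, so $x$ is nilpotent.
\end{rem}

\section{The Frobenius of a filtered ring}\label{sec:Frob}

Let $A$ be a filtered $E_\infty$-ring, with unit $\eta:\mS\to A^0$. Give each $A^w$ the trivial $C_p$-action and put $(A^t)^w=(A^w)^{tC_p}$. The Tate construction is lax symmetric monoidal, compatibly with the maps $X\to X^{hC_p}\to X^{tC_p}$ \cite[theorem I.3.1]{NS}. We therefore have a map of filtered $E_\infty$-rings $A\to A^t$. The multiplication $\mu:(A^w)^{\otimes p}\to A^{pw}$ is $C_p$-equivariant and natural in $w$.

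\begin{lem}\label{lem:Frob}
Let $g:Y\to\mS$ be a map of spectra, and suppose that $\eta g$ lifts to $A^w$, $w\ge0$. Then the composite $Y\to\mS\to(A^t)^0$ lifts to $(A^t)^{pw}$.
\end{lem}

\begin{proof}
The Tate diagonal $\Delta_Y:Y\to(Y^{\otimes p})^{tC_p}$ is natural in $Y$, and $\Delta_\mS$ is the unit of $\mS^{tC_p}$ \cite[\S III.1]{NS}. Let $\tilde g:Y\to A^w$ lift $\eta g$, and consider
\[
Y\xrightarrow{\Delta_Y}(Y^{\otimes p})^{tC_p}\xrightarrow{\tilde g^{\otimes p}}((A^w)^{\otimes p})^{tC_p}\xrightarrow{\mu}(A^{pw})^{tC_p}.
\]
Since $\mu\circ\eta^{\otimes p}=\eta$ equivariantly, the composite of this map with $(A^{pw})^{tC_p}\to(A^0)^{tC_p}$ is
\[
\eta^{tC_p}\circ(g^{\otimes p})^{tC_p}\circ\Delta_Y=\eta^{tC_p}\circ\Delta_\mS\circ g.
\]
This is $g$ followed by the unit of $A^t$.
\end{proof}

Let $t:\Sigma^\infty_+BC_p\to\mS$ be the transfer. For $x\in\pi_0A^w$, the equivariant map $\mu\circ x^{\otimes p}$ defines the total power $P(x):\Sigma^\infty_+BC_p\to A^{pw}$. We have $P(0)=0$. For an integer $i\ge0$, the total power of $i\in\pi_0\mS$ is the class of the $C_p$-set $\{1,\dots,i\}^p$. Counting orbits gives
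\begin{equation}\label{eqn:Power}
P(i\tau^a)=\tau^{pa}\Bigl(i+\frac{i^p-i}{p}\,t\Bigr).
\end{equation}

\begin{lem}\label{lem:Descent}
Suppose that $p^\ell\tau=0$ in $A$ and $\tau^b=0$ in $A^t$. Then $\tau^{\lambda b+p^\ell}=0$ in $A$, where $\lambda=1+p+\dots+p^{\ell-1}$.
\end{lem}

\begin{proof}
The image of $\tau^b$ in $\pi_0(A^{-b})^{hC_p}$ is the norm of a class
\[
y\in\pi_0(A^{-b})_{hC_p}=\pi_0(\Sigma^\infty_+BC_p\otimes A^{-b}).
\]
The composite of the norm with $(A^{-b})^{hC_p}\to A^{-b}$ is $t\otimes A^{-b}$. Hence $(t\otimes A^{-b})(y)=\tau^b$.

Suppose that $p^i\tau^a=0$, with $i\ge1$. By \eqref{eqn:Power},
\[
0=p^i\tau^{pa}+(p^{i(p-1)}-1)\,p^{i-1}\tau^{pa}\,t.
\]
The first term vanishes. The map $\tau^{pa}t$ is killed by $p^i$, and $p^{i(p-1)}-1$ is prime to $p$. So $p^{i-1}\tau^{pa}t:\Sigma^\infty_+BC_p\to A^{-pa}$ is null. Tensor this map with $A^{-b}$, apply it to $y$, and multiply. The result is
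\[
p^{i-1}\tau^{pa+b}=0.
\]
Starting from $(i,a)=(\ell,1)$ and repeating this $\ell$ times proves the lemma.
\end{proof}

\begin{proof}[Proof of proposition~\ref{prop:Frob}]
Put $B_0=A$ and $B_{i+1}=B_i^t$. Each $B_i$ is a commutative $A$-algebra, and so satisfies (1). By (2) and lemma~\ref{lem:Frob}, the map $J\to\mS\to B_j^0$ lifts to a map $\tilde f:J\to B_j^{p^j}$. By (3), there is a class $\sigma\in\pi_0(J\otimes A^{-D})$ with $(f\otimes A^{-D})(\sigma)=\tau^D$. Let $z$ be the image of $\sigma$ under
\[
J\otimes A^{-D}\to B_j^{p^j}\otimes B_j^{-D}\to B_j^{p^j-D}.
\]
Then $\tau^{p^j}z=\tau^D$, that is,
\[
\tau^D\bigl(1-\tau^{p^j-D}z\bigr)=0.
\]
Since $p^j>D$ and $\tau$ is nilpotent, the second factor is a unit in $\pi_0B_j^0$. Thus $\tau^D=0$ in $B_j$. Applying lemma~\ref{lem:Descent} $j$ times gives $\tau^b=0$ in $A$ for
\[
b=\lambda^jD+p^\ell(1+\lambda+\dots+\lambda^{j-1})\le\lambda^j(D+jp^\ell).\qedhere
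\]
\end{proof}

\section{Localizing above a line}\label{sec:Loc}

In this section we fix $m\ge0$ and drop it from the notation $q,d,T,\sV,L,\Gamma$.

\subsection{Tate cohomology of $\sA(m)$}
Let $\sA(m)$ be the subalgebra of the Steenrod algebra generated by $Sq^1,\dots,Sq^{2^m}$ if $p=2$, and by $\beta,P^1,\dots,P^{p^{m-1}}$ if $p$ is odd. Put $\sA(-1)=\F_p$. In the two cases, the dual is
\begin{align*}
\sA(m)_*&=\F_2[\xi_1,\dots,\xi_{m+1}]/(\xi_i^{2^{m+2-i}}),\\
\sA(m)_*&=\F_p[\xi_1,\dots,\xi_m]/(\xi_i^{p^{m+1-i}})\otimes\Lambda(\tau_0,\dots,\tau_m).
\end{align*}
Let $K=\sA_*\square_{\sA(m)_*}\F_p$ and $\bar K=K/\F_p$. We need three numerical facts.
\begin{enumerate}
\item[(i)] $\sA(m)_*$ is concentrated in degrees $\le T$.
\item[(ii)] $\bar K$ is concentrated in degrees $\ge q$.
\item[(iii)] $\Ext^{s,u}_{\sA(m)_*}(\F_p,\F_p)=0$ for $u>s(q-1)$.
\end{enumerate}
The first two are read off from the degrees of the generators. The third holds on the $E_1$-page of the May spectral sequence. There the generators with $s=1$ have degree at most $q-1$. For odd $p$ there are also generators with $s=2$, of degree less than $2p^{m+1}\le2(q-1)$.

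Reduction mod $\tau$, followed by restriction, is a symmetric monoidal functor
\[
\rho^*:\Syn\to\Stable(\sA(m)_*).
\]
It preserves colimits and takes the spheres to compact generators. So its right adjoint $\rho_*$ preserves colimits and satisfies the projection formula. On comodules, $\rho_*$ is $\sA_*\square_{\sA(m)_*}-$. In particular $\rho_*\one=K$ and $\rho_*\sA(m)_*=\sA_*=\nu H/\tau$.

Let $\hat\one$ be the finite localization of the unit of $\Stable(\sA(m)_*)$ away from $\sA(m)_*$. Its modules form the stable module category of $\sA(m)$, and the fiber of $\one\to\hat\one$ is a minimal projective resolution $P_\bullet$ of $\F_p$ \cite[\S9.6]{HPS}. Put
\[
\hat K=\rho_*\hat\one,\qquad P=\rho_*P_\bullet=\fib(K\to\hat K).
\]
The map $K\to\hat K$ is a map of commutative algebras.

\begin{lem}\label{lem:P}
The object $P$ lies in $\sV(T)$, and in the localizing ideal generated by $\nu H/\tau$. Moreover $\hat K\otimes\nu H=0$ and $\hat K\otimes P=0$.
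\end{lem}

\begin{proof}
The object $P$ has an exhaustive increasing filtration with quotients $\Sigma^i\rho_*P_i$, $i\ge0$. Each $\rho_*P_i$ is a sum of shifts of $\sA_*$. By (i) and (iii), its primitives lie in degrees $\ge-i(q-1)-T$. So the homotopy of $\Sigma^i\rho_*P_i$ lies in filtration $s=-i$ and in stems $n\ge-i(q-2)-T$, where $ds-n\le T$.

As $\sA_*$ is a sum of shifts of $\sA(m)_*$, we have $\hat K\otimes\nu H=\rho_*(\hat\one\otimes\sA_*)=0$. The last assertion follows.
\end{proof}

\subsection{Vanishing lines}
The class $\sV(c)$ is closed under extensions and filtered colimits. Tensoring with $S^{n,n+s}$ takes it to $\sV(c+ds-n)$. Let $I=\fib(\one\to K)$. The factorization $\one\to\one/\tau\to K$ gives a cofiber sequence
\begin{equation}\label{eqn:I}
S^{0,-1}\to I\to\Sigma^{-1}\bar K,
\end{equation}
and the composite $S^{0,-1}\to I\to\one$ is $\tau$.

\begin{lem}\label{lem:Lines}
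Let $Y\in\sV(c)$.
\begin{enumerate}
\item If $N$ is a comodule concentrated in degrees $\ge e$, then $Y\otimes N\in\sV(c-e)$.
\item $Y\otimes I\in\sV(c-\frac12)$.
\item If $Y$ and $Y'\in\sV(c')$ are $\one/\tau$-modules, then $Y\otimes_{\one/\tau}Y'\in\sV(c+c')$.
\end{enumerate}
\end{lem}

\begin{proof}
The object $\one/\tau$ has cells $S^{0,0}$ and $S^{1,-1}$, so $Y/\tau\in\sV(c)$. The comodule $N$ is a filtered colimit of finite extensions of objects $S^{i,i}/\tau$ with $i\ge e$. This proves (1). Part (2) follows from (1), (ii) and \eqref{eqn:I}, since $-d\le-\frac12$ and $d+1-q=-\frac12$.

For (3), represent $Y$ and $Y'$ by minimal complexes of injective comodules \cite[appendix B]{Kra}. The differential of a minimal complex vanishes on primitives, so the primitives are the homotopy groups. Hence the term of $Y$ in cohomological degree $s$ is concentrated in internal degrees $\ge(d+1)s-c$, and similarly for $Y'$. The tensor product is a complex of injectives satisfying the same bound with $c+c'$ in place of $c$.
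\end{proof}

\begin{lem}\label{lem:Conv}
If $X$ is bounded below, then $\lim_rI^{\otimes r}\otimes\nu X/\tau=0$.
\end{lem}

\begin{proof}
Let $X$ be $e$-connective and put $Y=\nu X/\tau$. By \eqref{eqn:I}, the map of $\one/\tau$-modules $I/\tau\to\one/\tau$ factors through $\Sigma^{-1}\bar K/\tau$. So $I^{\otimes(r+i)}\otimes Y\to I^{\otimes r}\otimes Y$ factors through
\[
(\Sigma^{-1}\bar K)^{\otimes i}\otimes I^{\otimes r}\otimes Y.
\]
This object is built by extensions and filtered colimits from objects $S^{n,w}/\tau$ with $n\ge e+i$. It therefore has no homotopy in stems less than $e+i$. Thus the tower is pro-zero on each homotopy group.
\end{proof}

\subsection{The localization}
Define
\[
L=\Tot(\hat K^{\otimes *+1}),\qquad L^{(r)}=\Tot_{r-1}(\hat K^{\otimes *+1}),\qquad Q^{(r)}=\Tot_{r-1}(K^{\otimes *+1}).
\]
By \eqref{eqn:Tot}, the tower $Q^{(*)}$ has layers $K\otimes I^{\otimes i}$, $i\ge0$. The map $I\to\fib(\one\to\hat K)$ has cofiber $P$, which is killed by $\hat K$. So the tower $L^{(*)}$ has layers $\hat K\otimes I^{\otimes i}$. It follows that the tower
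\[
F^{(r)}=\fib(Q^{(r)}\to L^{(r)})
\]
has layers $P\otimes I^{\otimes i}$, which lie in $\sV(T-i/2)$ by lemmas~\ref{lem:P} and \ref{lem:Lines}. In each bidegree, the homotopy groups of this tower are thus eventually constant. Putting $F=\lim_rF^{(r)}$ and $G^{(r)}=\fib(F\to F^{(r)})$, we obtain
\begin{equation}\label{eqn:FG}
F\in\sV(T),\qquad G^{(r)}\in\sV(T-r/2).
\end{equation}
The map $\Gamma\to F$ has cofiber $\Sigma\lim_rI^{\otimes r}$. By lemma~\ref{lem:Conv} with $X=\mS$, it is an equivalence mod $\tau$.

\begin{lem}\label{lem:Complete}
If $X$ is bounded below and $Y=\nu X/\tau^a$, then $L\otimes Y\simeq\lim_rL^{(r)}\otimes Y$. In particular $L\otimes\nu H/\tau^a=0$.
\end{lem}

\begin{proof}
We may assume $a=1$. Lemma~\ref{lem:Conv} gives $Y\simeq\lim_rQ^{(r)}\otimes Y$. By \eqref{eqn:FG} and lemma~\ref{lem:Lines}(1), we have $\Gamma\otimes Y\simeq F\otimes Y\simeq\lim_rF^{(r)}\otimes Y$. Taking cofibers proves the first assertion. The second follows, since $L^{(r)}\otimes\nu H=0$ by lemma~\ref{lem:P}.
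\end{proof}

\begin{proof}[Proof of proposition~\ref{prop:Loc}]
(1) The object $\Gamma\otimes\nu X/\tau^a$ is a finite extension of the objects $S^{0,-i}\otimes F\otimes H_*X$, $0\le i<a$. Apply \eqref{eqn:FG} and lemma~\ref{lem:Lines}(1).

(2) We may assume $a=1$. Lemmas~\ref{lem:P} and \ref{lem:Complete} give $L\otimes P=0$, and hence $L\otimes F^{(r)}=0$. Therefore $L\otimes\Gamma/\tau\simeq L\otimes G^{(r)}/\tau$ for every $r$. This object is the cofiber of a map
\[
F/\tau\otimes_{\one/\tau}G^{(r)}/\tau\to G^{(r)}/\tau.
\]
By lemma~\ref{lem:Lines}(3), it lies in $\sV(2T-r/2)$. As $r$ is arbitrary, it is zero.

(3) Let $Z$ be the $T$-skeleton of a minimal cell structure on $H$, and put $Y=\nu(H/Z)/\tau^a$. The homotopy of $Y$ lies in stems greater than $T$, so $\pi_{1,0}Y=0$. By (1), $\Gamma\otimes Y\in\sV(-1)$, so $\pi_{0,0}(\Gamma\otimes Y)=0$. Hence $\pi_{1,0}(L\otimes Y)=0$. Now $\nu Z\to\nu H\to\nu(H/Z)$ is a cofiber sequence and $L\otimes\nu H/\tau^a=0$. We conclude that
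\begin{equation}\label{eqn:Z}
\pi_{0,0}(L\otimes\nu Z/\tau^a)=0.
\end{equation}

The object $S^{0,-T}\otimes\nu Z$ is a finite extension of spheres $S^{n,w}$ with $w\le0$. By lemma~\ref{lem:Weight0}, maps from such spheres to $H\otimes\one$ are unchanged by inverting $\tau$. So the inclusion $Z\to H$ lifts to a map
\[
S^{0,-T}\otimes\nu Z\to H\otimes\one,
\]
whose restriction to the bottom cell is $\tau^T$. Tensor this map with $L/\tau^a$. The bottom cell becomes null by \eqref{eqn:Z}, which proves (3).
\end{proof}

\section{Tate vanishing in the layers}\label{sec:Tate}

We keep the notation of section~\ref{sec:Loc}, and localize all spectra at $p$. Put $B=\Sigma^\infty_+B\Sigma_p$, and let $t':B\to\mS$ be the transfer. There is the usual tower of spectra under $\mS$
\[
\dots\to U_2\to U_1\to U_0,
\]
with limit $\mS^{t\Sigma_p}$; see \cite{GM}. Here $U_b$ is the cofiber of the norm map $B\to DB$ followed by restriction to the $b$-skeleton of a minimal cell structure. For $p=2$, it is $\Sigma\mathbb{RP}^\infty_{-b-1}$. The spectrum $U_0$ is the cofiber of $t'$, and $H^*U_b$ is the part in degrees $\ge-b$ of
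\[
\sP=\Sigma\hat H^*(\Sigma_p;\F_p).
\]

We use two algebraic results.
\begin{enumerate}
\item[(iv)] The $\sA(m)$-module $\sP$ has a $\ZZ$-indexed filtration, finite in each degree, whose quotients are shifts of $\sA(m)\otimes_{\sA(m-1)}\F_p$. See \cite{LDMA} for $p=2$, and the description of the Singer construction in \cite[\S2]{AGM} for all $p$.
\item[(v)] The cohomology of $\sA(m)$ is a finitely generated algebra, and the cohomology of any finite module is finitely generated over it \cite{Wil, Dru}. In particular, the cohomology of $\sA(m-1)$ is a finite module over that of $\sA(m)$.
\end{enumerate}

\begin{lem}\label{lem:ProZero}
Let $N$ be a finite $\sA(m)_*$-comodule that is free over $\sA(m-1)$. Then the tower $\{\hat\one\otimes N\otimes H_*U_b\}_b$ is pro-zero.
\end{lem}

\begin{proof}
By (iv), $N^\vee\otimes\sP$ has a filtration, finite in each degree, whose quotients are shifts of the free module $\sA(m)\otimes_{\sA(m-1)}N^\vee$. So $N^\vee\otimes\sP$ is free over $\sA(m)$. Choose a homogeneous basis.

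The submodule $N^\vee\otimes H^*U_b$ is bounded below. As $\sA(m)$ is finite, it lies in the free submodule generated by the basis elements above some degree. That submodule is bounded below, so it lies in $N^\vee\otimes H^*U_{b'}$ for large $b'$. Dually, $N\otimes H_*U_{b'}\to N\otimes H_*U_b$ factors through a sum of shifts of $\sA(m)_*$, which is killed by $\hat\one$.
\end{proof}

\begin{lem}\label{lem:Koszul}
There is a compact object $V$ of $\Stable(\sA(m)_*)$ such that $\rho^*\Gamma_{m-1}$ lies in the localizing ideal generated by $V$, and such that $\hat\one\otimes DV\simeq\hat\one\otimes N$ for a finite comodule $N$ that is free over $\sA(m-1)$.
\end{lem}

\begin{proof}
For $m=0$, take $V=\one$. Let $m\ge1$. Choose finitely many homogeneous generators of positive filtration for the cohomology of $\sA(m)$. Let $y_1,\dots,y_r$ be those whose stem $n$ and filtration $s$ satisfy $d_{m-1}s-n>0$. Put
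\[
V=\one/y_1\otimes\dots\otimes\one/y_r.
\]

The homotopy groups of $\rho^*\Gamma_{m-1}$ are those of $K\otimes\Gamma_{m-1}$. The comodule $K$ is built from the $S^{i,i}/\tau$ with $i\ge0$. So $K\otimes\Gamma_{m-1}$ lies in $\sV_{m-1}(T_{m-1})$, by proposition~\ref{prop:Loc}(1). Hence $\rho^*\Gamma_{m-1}[y_i^{-1}]=0$ for each $i$. The fiber of $\one\to\one[y_i^{-1}]$ is a colimit of finite extensions of shifts of $\one/y_i$. Tensoring these fibers together proves the first assertion.

By (iii) for $m-1$, the generators other than the $y_i$ restrict to zero on $\sA(m-1)$. By (v), the cohomology of $\sA(m-1)$ with coefficients in $V$ is therefore finitely generated over the algebra generated by the $y_i$. Each $y_i$ acts nilpotently on $V$, so this cohomology is finite-dimensional. Thus $V$ is a perfect complex over $\sA(m-1)$, and so is $DV$. In the stable module category of $\sA(m)$, the object $DV$ is represented by a finite module $N$. This module is stably trivial over $\sA(m-1)$, and so is free over it.
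\end{proof}

Let $A_m$ be as in section~\ref{sec:Main}. Define an exact functor $\Phi$ on $\Syn$ by
\[
\Phi(Y)=\sHom(\Gamma_{m-1},A_m\otimes Y),
\]
so that $\Phi(\one)=A'_m$.

\begin{lem}\label{lem:TateVan}
We have $\lim_b\Phi(\nu U_b)=0$.
\end{lem}

\begin{proof}
Lemma~\ref{lem:Complete}, applied to $X=R\otimes U_b$, gives
\[
A_m\otimes\nu U_b\simeq\lim_rL^{(r)}\otimes\nu R/\tau^a\otimes\nu U_b.
\]
Each $L^{(r)}$ is a finite extension of objects $\hat K\otimes I^{\otimes i}$. Exchanging limits, it is enough to show that $\lim_b\sHom(\Gamma_{m-1},\hat K\otimes Y\otimes\nu U_b)$ vanishes for every $Y\in\Syn$. By the projection formula and adjunction, this limit is
\[
\rho_*\sHom(\rho^*\Gamma_{m-1},Y'),\qquad Y'=\lim_b\,\hat\one\otimes\rho^*Y\otimes H_*U_b.
\]
With $V$ and $N$ as in lemma~\ref{lem:Koszul}, lemma~\ref{lem:ProZero} gives
\[
\sHom(V,Y')\simeq\lim_b\,\rho^*Y\otimes\hat\one\otimes N\otimes H_*U_b=0.
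\]
The objects $V'$ with $\sHom(V',Y')=0$ form a localizing ideal, which therefore contains $\rho^*\Gamma_{m-1}$.
\end{proof}

\begin{proof}[Proof of proposition~\ref{prop:Tate}]
Apply the total power to the relation $p^k=0$ in $\pi_0R$. As in the proof of lemma~\ref{lem:Descent}, we find that $p^{k-1}t:\Sigma^\infty_+BC_p\to R$ is null. The transfer $t'$ factors through $t$, so $R\otimes p^{k-1}t'$ is null. Since $\nu$ is monoidal and $\nu R$ is a tensor factor of $A_m$, it follows that
\begin{equation}\label{eqn:Null}
p^{k-1}\,\Phi(\nu t')=0.
\end{equation}

The map $t'$ is zero on $H_*$, so $\one\to\nu U_0\to\nu\Sigma B$ is a cofiber sequence. Rotating it gives a cofiber sequence
\[
S^{0,1}\otimes\nu B\xrightarrow{\tilde t}\one\to\nu U_0,
\]
with $\tau\tilde t=\pm\nu t'$ by (a). The map $\Phi(\one)\to\Phi(\nu U_0)$ factors through $\lim_b\Phi(\nu U_b)$, which is zero by lemma~\ref{lem:TateVan}. So $\Phi(\tilde t)$ has a section. By \eqref{eqn:Null}, $\Phi(\tilde t)$ is killed by $p^{k-1}\tau$. Hence $p^{k-1}\tau$ kills $\Phi(\one)=A'_m$.
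\end{proof}

\section{Classes of large filtration}\label{sec:Ex}

Let $v_h\in\pi_{2p^h-2}\MU$ be the coefficient of $x^{p^h}$ in the $p$-series. It maps to zero in $H_*\MU$, so $v_h^i$ has Adams filtration at least $i$. The examples are obtained by forcing the $p^k$-series to vanish.

\begin{prop}\label{prop:Ex}
For all $h\ge1$ and $k\ge2$, there is a connective $E_\infty$-algebra $R$ over $\MU$ in which $p^k=0$ and $v_h^{p^{h(k-1)}}\ne0$.
\end{prop}

\begin{proof}
Let $E$ be the Lubin--Tate theory of height $h$ over $\overline\F_p$, and let $e$ be its connective cover. Let $\MUP$ be the Thom spectrum of $\ZZ\times BU$. By Burklund--Schlank--Yuan \cite[\S8]{BSY}, there is an $E_\infty$-map $\iota:\MUP\to E$. It makes $e$ an $E_\infty$-algebra over $\MU$. Let $x\in e^2(\mathbb{CP}^\infty)$ be the resulting orientation.

Put $\gamma=1+p^k$. By the Goerss--Hopkins--Miller theorem \cite{GH}, multiplication by $\gamma$ on the formal group induces an $E_\infty$-automorphism $\psi$ of $E$. The two $E_\infty$-orientations $\iota$ and $\psi\iota$ differ by an infinite loop map
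\[
\chi:\ZZ\times BU\to GL_1E=GL_1e,
\]
the cannibalistic class; see \cite{ABGHR}. Its restriction to $\{1\}\times\mathbb{CP}^\infty$ is the ratio of the two Thom classes of the tautological line bundle, namely $[\gamma](x)/x$. Write
\[
\frac{[\gamma](x)}{x}-1=\sum_{i\ge0}c_ix^i,\qquad c_i\in\pi_{2i}e.
\]
Then $c_0=p^k$.

Put $\Lambda=e\otimes\Sigma^\infty_+(\ZZ\times BU)$. Then $\pi_*\Lambda=e_*[b_0^{\pm1},b_1,b_2,\dots]$, where the $b_i\in e_{2i}(\{1\}\times\mathbb{CP}^\infty)$ are dual to the powers of $x$. We have two maps of commutative $e$-algebras $\Lambda\to e$: the augmentation, and the map induced by $\chi$. Use them to form
\[
R=e\otimes_\Lambda e.
\]
The augmentation is the quotient by the regular sequence $b_0-1,b_1,b_2,\dots$, and $\chi$ takes this sequence to $c_0,c_1,c_2,\dots$. So, as an $e$-module,
\[
R\simeq\colim_rR_r,\qquad R_r=e/c_0\otimes_e\dots\otimes_ee/c_{r-1}.
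\]
In particular $R$ is connective, and $p^k=0$ in $\pi_0R$. The cofiber of $R_r\to R$ is $(2r+1)$-connective, so $\pi_iR_r\to\pi_iR$ is injective for $i<2r$.

Let $K(h)$ be the quotient of $E$ by a regular sequence generating the maximal ideal of $\pi_0E$. It has a unital product as an $E$-module \cite{Str}, and $v_h$ is a unit in $\pi_*K(h)$. Over $\pi_*K(h)$, the series $[p^k](x)$ is divisible by $x^{p^{hk}}$, so $[\gamma](x)\equiv x$ modulo $x^{p^{hk}}$.

Take $r=p^{hk}-1$. Then $c_0,\dots,c_{r-1}$ vanish in $\pi_*K(h)$. The unit $e\to K(h)$ therefore extends over each $e/c_i$ with $i<r$. Multiplying these extensions gives a map of $e$-modules $R_r\to K(h)$ that preserves the unit. Hence all powers of $v_h$ are non-zero in $\pi_*R_r$. Finally, $v_h^{p^{h(k-1)}}$ has degree $2(p^{hk}-p^{h(k-1)})<2r$, so it remains non-zero in $\pi_*R$.
\end{proof}

\begin{proof}[Proof of the lower bounds in theorems~\ref{thm:Main} and \ref{thm:May}]
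Proposition~\ref{prop:Ex} gives
\[
g_k(2p^{hk})\ge p^{h(k-1)}\qquad\text{for all }h\ge1.
\]
The function $g_k$ is non-decreasing, and the class $p\in\pi_0H\ZZ/p^k$ shows that $g_k(0)\ge1$. This gives $g_k(n)\ge c_1n^{1-1/k}$.

For theorem~\ref{thm:May}, take $x=v_h$ in the ring of proposition~\ref{prop:Ex}. It has degree $n=2p^h-2$, and its order of nilpotence exceeds $(n/2)^{k-1}$.
\end{proof}

\end{document}
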